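\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bE}{\mathbf{E}}
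\newcommand{\dl}{\bar\Delta}
\newcommand{\dn}{\bar\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Cumulants of the zero range process]{The Dean--Kawasaki equation and the cumulants of all orders of the zero range process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hamiltonian of the generalized Dean--Kawasaki equation determines every cumulant of the density of the symmetric zero range process, out of equilibrium, in every dimension, and on every bounded time interval. On the torus of side $N$, the $n$th cumulant multiplied by $N^{d(n-1)}$ converges with error $N^{-\min(d,2)+\ve}$. The jump rate is any function whose increments lie between two positive constants. No duality, integrability, or smallness is assumed.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we identify the fluctuations of every order of the symmetric zero range process with those predicted by the generalized Dean--Kawasaki equation
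\begin{equation}\label{DK}
\partial_t\rho=\Delta\Phi(\rho)-\sqrt{2N^{-d}}\,\nabla\cdot\big(\Phi^{\frac12}(\rho)\,\xi\big)\quad\text{in }\TT^d\times(0,T).
\end{equation}
Here $N^d$ is the number of lattice sites, $\Phi$ is the mean jump rate, and $\xi$ is a vector-valued space-time white noise. Fehrman and Gess \cite{FG24} constructed unique solutions of \eqref{DK} for spatially correlated Stratonovich noise. Their first motivation was to describe the zero range process far from equilibrium.

The two classical tests of such a description are the central limit theorem and the large deviations principle. The first sees only the linearization of \eqref{DK}. The second sees the nonlinearity, but only on exponentially rare events. The equation predicts more than this. It says that the $n$th cumulant of the empirical density is of order $N^{-d(n-1)}$, and it gives the coefficient for every $n$. We prove this prediction.

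Let $\eta_s$ be the zero range process on $\TT^d_N=(\Z/N\Z)^d$, in which a site holding $k$ particles sends one to each of its neighbors at rate $g(k)$. We start it from the local equilibrium product measure with a profile $\rho_0$. For $0\le t_1<\dots<t_J\le T$ and $f_1,\dots,f_J\in C^\infty(\TT^d)$ let
\[
F_N=\sum_{j=1}^J\sum_{x\in\TT^d_N}f_j(x/N)\,\eta_{N^2t_j}(x).
\]
Formally, and to leading order in $N$, the logarithmic Laplace transform of \eqref{DK} solves the Hamilton--Jacobi equation with Hamiltonian
\[
\cH(\rho,p)=\int_{\TT^d}\Phi(\rho)\big(\Delta p+|\nabla p|^2\big).
\]
The characteristics associated with $\lambda F_N$ solve
\begin{equation}\label{Ham}
\begin{aligned}
&\partial_t\rho=\Delta\Phi(\rho)-2\nabla\cdot(\Phi(\rho)\nabla p),\qquad \partial_tp=-\Phi'(\rho)\big(\Delta p+|\nabla p|^2\big)\quad\text{for }t\neq t_j,\\
&p(t_j)=p(t_j+)+\lambda f_j,\qquad p(T+)=0,
\end{aligned}
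\end{equation}
with $\rho$ continuous and $p$ left-continuous in time. The randomness of the initial state gives the boundary condition
\begin{equation}\label{bc}
\Phi(\rho(0))=\Phi(\rho_0)\,e^{p(0)}.
\end{equation}
This system has a unique solution in formal power series $\rho=\sum_{n\ge0}\lambda^n\rho^{(n)}$ and $p=\sum_{n\ge1}\lambda^np^{(n)}$. The function $\rho^{(0)}$ is the hydrodynamic limit, and each further coefficient solves a linear parabolic equation (see Section~\ref{sec_ham}). The predicted cumulants are
\begin{equation}\label{Lam}
\Lambda_n=(n-1)!\,\sum_{j=1}^J\int_{\TT^d}f_j\,\rho^{(n-1)}(t_j).
\end{equation}
We write $\kappa_n$ for the $n$th cumulant of a random variable.

\begin{thm}[Theorem~\ref{thm_full}]\label{main}
Let $d\ge1$, let $g(0)=0$ and $0<a_-\le g(k+1)-g(k)\le a_+<\infty$ for all $k$, and let $\rho_0\in C^\infty(\TT^d)$ be positive. For every $n\ge1$ and $\ve>0$ there is a constant $c$ such that, for all $N$,
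\[
\big|N^{-d}\kappa_n(F_N)-\Lambda_n\big|\le c\,N^{-\min(d,2)+\ve}.
\]
\end{thm}

The second result isolates the fluctuations created by the dynamics. It corresponds to \eqref{DK} with deterministic initial data. Let $\Lambda_n^{\mathrm{dyn}}$ be defined by \eqref{Lam}, with \eqref{bc} replaced by $\rho(0)=\rho_0$.

\begin{thm}[Theorem~\ref{thm_cond}]\label{main2}
Under the same assumptions, the cumulants of $F_N$ conditional on $\eta_0$ satisfy, for every $n\ge1$, $q<\infty$, and $\ve>0$,
\[
\big|N^{-d}\,\E[\kappa_n(F_N\,|\,\eta_0)]-\Lambda^{\mathrm{dyn}}_n\big|\le cN^{-\min(d,2)+\ve},
\]
and $N^{-d}\kappa_n(F_N\,|\,\eta_0)$ is within $cN^{-d/2+\ve}$ of its mean in $L^q$.
\end{thm}

\subsection{Elements of the proof}

The $n$th centered moment of $F_N$ is of order $N^{nd/2}$ for even $n$, while its cumulant is of order $N^d$. Theorem~\ref{main} therefore asserts cancellations of arbitrarily high polynomial order in $N$. We obtain them from regularity estimates for the conditional cumulants, viewed as functions of the configuration.

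Let $D_x$ denote the effect of adding a particle at $x$. An added particle moves as a random walk with generator $\omega\dl$, where $\dl$ is the lattice Laplacian and $\omega=g(\eta+1)-g(\eta)$. We first show that the transition kernel of this walk obeys the upper bound of the heat kernel, up to a factor $N^\ve$. Qualitative homogenization is enough for this, provided it is applied at every scale between $N^\ve$ and $N^{1-\ve}$. Because $\omega$ is a scalar, a conserved pairing of the forward and backward kernels then turns the upper bound into a bound for the Laplacian of the kernel (Proposition~\ref{prop_kernel}).

Differences $D_{x_1}\cdots D_{x_k}$ involve $k$ added particles, whose interaction is not small. We order these particles by priority. The last one does not affect the others, so the one-particle estimates apply to it. The differences are symmetric in $x_1,\dots,x_k$, so the same estimates hold in each variable. This gives bounds by sums over trees, and these bounds are preserved by the nonlinear recursion for the cumulants (Proposition~\ref{prop_un}).

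The tree bounds show that the conditional cumulants, averaged over a local equilibrium, solve the Hamilton--Jacobi equation up to an error $N^{-\min(d,2)+\ve}$. All derivatives with respect to the profile are bounded by $N^\ve$. Interpolation therefore allows us to differentiate the error without losing the rate, which closes an induction on $n$.

\subsection{Applications}

\subsubsection*{Correlations of all orders}
By polarization, Theorem~\ref{main} identifies every joint cumulant of the empirical density, at equal or different times. For smooth test functions, this justifies the computation of correlations by expanding the Hamilton--Jacobi equation in macroscopic fluctuation theory \cite{MFT}. Constant profiles give the multi-time correlations of the stationary process.

\begin{example}\label{ex3}
With $\chi=\Phi/\Phi'$, the third cumulant is (see Remark~\ref{rem3})
\[
\Lambda_3=\int_{\TT^d}(\chi\chi')(\rho_0)\,p^{(1)}(0)^3+\int_0^T\!\!\int_{\TT^d}\Big(6\Phi'(\rho^{(0)})\rho^{(1)}|\nabla p^{(1)}|^2+3\Phi''(\rho^{(0)})(\rho^{(1)})^2\Delta p^{(1)}\Big).
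\]
The first term comes from the initial state, the second from the dependence of the noise in \eqref{DK} on $\rho$, and the third from the nonlinearity of the diffusion. The linearized equation misses the last two.
\end{example}

\subsubsection*{The first non-Gaussian correction}
The moments of the fluctuation field have the following Edgeworth expansion.

\begin{cor}\label{cor_edge}
Let $Y_N=N^{-d/2}(F_N-\E F_N)$, and let $\mathcal Z$ be a centered Gaussian variable with variance $\Lambda_2$. For every polynomial $\varphi$ and every $\ve>0$,
\[
\E\varphi(Y_N)=\E\varphi(\mathcal Z)+\frac{\Lambda_3}{6N^{d/2}}\,\E\varphi'''(\mathcal Z)+O\big(N^{-\min(d,2)+\ve}\big).
\]
If $\mathcal Z$ is given the variance of $Y_N$ instead, the error is $O(N^{-d}+N^{-d/2-\min(d,2)+\ve})$.
\end{cor}

The error is $o(N^{-d/2})$ for $d\le3$ in the first form, and for every $d$ in the second.

\subsection{Comments on the results and assumptions}

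\subsubsection*{The rate}
For $d\ge2$ the exponent $2$ cannot be improved. If $g(k)=k$, $J=1$, $t_1>0$, and $f_1=\rho_0-2=\cos(2\pi x_1)$, then $N^{-d}\E F_N=\frac12\exp(-2N^2t_1(1-\cos(2\pi/N)))$, which is at distance of order $N^{-2}$ from its limit. We do not prove optimality for $d=1$. We also do not control the growth of the constants in $n$.

\subsubsection*{The jump rate and the initial datum}
The ratio $a_+/a_-$, the oscillation of $\rho_0$, and the time $T$ are arbitrary. The proof does use $a_->0$ and $\rho_0>0$, so bounded jump rates and profiles with vacuum are not covered.

\subsubsection*{The stochastic PDE}
Equation \eqref{DK} enters through its Hamiltonian. Equivalently, \eqref{Ham} is the Euler--Lagrange system of the rate function that governs its small noise limit \cite{FG23}. Our theorems concern the particle system, and we make no claim about the cumulants of the kinetic solutions of \cite{FG24} themselves.

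\subsection{Overview of the literature}

Equilibrium fluctuations of the zero range process are due to Brox and Rost \cite{BR}; see \cite{KL,Spohn} for background. Out of equilibrium, central limit theorems were proved in one dimension by Ferrari, Presutti, and Vares \cite{FPV}, Chang and Yau \cite{CY}, and Jankowski \cite{Jan}. Jara and Menezes \cite{JM} and Landim and Sethuraman \cite{LS} treat exclusion processes in dimensions $d\le3$. Marahrens, Menegaki, and Mouhot \cite{MMM} give rates in the hydrodynamic limit of the zero range process for $d\le2$. These works concern the first two orders of fluctuations. Large deviations are studied in \cite{BKL,FG23}. They describe the limit of $N^{-d}\log\E e^{\lambda F_N}$ for real $\lambda$, which does not control its derivatives beyond the first.

Higher cumulants are understood for models with a special structure. For the symmetric exclusion process, whose correlations solve closed equations, see Derrida, Lebowitz, and Speer \cite{DLS} and Erhard and Hairer \cite{EH}. For mean-field systems see Duerinckx \cite{Due}, and for dilute hard spheres see Bodineau, Gallagher, Saint-Raymond, and Simonella \cite{BGSS}. Cornalba and Fischer \cite{CoF} showed that a discretized Dean--Kawasaki equation approximates independent particles to high order, and \cite{CFIR} treats weak interactions. A central limit theorem for the stochastic PDE is due to Clini and Fehrman \cite{ClF}. We know of no earlier proof that a cumulant of order three or more converges at its natural scale, out of equilibrium, for a non-integrable diffusive lattice gas with local interactions.

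Several ideas below come from elsewhere. The added particles are the second class particles of the basic coupling. Their use parallels the Helffer--Sj\"ostrand representation as applied in \cite{NS,GOS}. Higher differences in the number of particles appear in \cite{GGMN}, and regularity for repeatedly linearized equations in \cite{AFK}. The iteration over scales follows Avellaneda and Lin \cite{AL}, and the energy estimate for a scalar coefficient is the one behind the duality method of Pierre and Schmitt \cite{PS}. Iterating a covariance identity to bound cumulants follows \cite{NP,Due}. We use two results on balanced random walks, from \cite{KT,DG,DGR}, which are stated in Theorem~\ref{thm_cited}.

\subsection{Organization of the paper}
Section~\ref{sec_def} defines the process and the added particles. Section~\ref{sec_ham} solves \eqref{Ham} in power series. Section~\ref{sec_kernel} proves the kernel estimates, and Section~\ref{sec_apriori} deduces the tree bounds. The main results are proved in Section~\ref{sec_conv}.

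\section{The definition of the process}\label{sec_def}

\begin{assumption}\label{ass}
We have $g(0)=0$, and $a(k):=g(k+1)-g(k)\in[a_-,a_+]\subset(0,\infty)$ for all $k\ge0$.
\end{assumption}

This assumption is in force throughout. The letter $e$ ranges over the $2d$ unit vectors of $\Z^d$, and $\dn_ev(x)=v(x+e)-v(x)$ and $\dl=\sum_e\dn_e$. For a function $U$ of a configuration $\eta\colon\TT^d_N\to\N_0$ let
\[
D_xU(\eta)=U(\eta+\delta_x)-U(\eta),\qquad \sg_xU(\eta)=g(\eta(x))\,U(\eta-\delta_x),
\]
and let $D_\bx=D_{x_1}\cdots D_{x_k}$ for $\bx=(x_1,\dots,x_k)$. The generator of the zero range process is
\[
\cL U(\eta)=\sum_{x,e}g(\eta(x))\big(U(\eta-\delta_x+\delta_{x+e})-U(\eta)\big)=\sum_{x,e}\sg_x\big(D_{x+e}U-D_xU\big)(\eta).
\]
Given the number $|\eta|$ of particles, this is a finite Markov chain. We construct it from independent Poisson processes on $\R_+^2$, one for each pair $(x,e)$. A point $(s,v)$ moves a particle from $x$ to $x+e$ if $v\le g(\eta_{s-}(x))$. This construction preserves the order of configurations.

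For $\varrho>0$ let
\[
\nu_\varrho(k)=\frac{1}{Z(\Phi(\varrho))}\,\frac{\Phi(\varrho)^k}{g(1)\cdots g(k)},
\]
where $Z$ normalizes and $\Phi(\varrho)$ is chosen so that the mean is $\varrho$. Then $\Phi$ is a smooth bijection of $(0,\infty)$ with $\Phi'>0$. The law $\nu_\varrho$ has variance $\chi=\Phi/\Phi'$ and all exponential moments. Locally uniformly in $\varrho$,
\begin{equation}\label{decay}
\nu_\varrho(j)\le c\,2^{-(j-k)}\nu_\varrho(k)\quad\text{for }j\ge k.
\end{equation}
For a profile $\rho$ on $\TT^d$ we write $\nu_\rho=\bigotimes_x\nu_{\rho(x/N)}$, with expectation $E_\rho$. For constant profiles these measures are reversible \cite{KL}.

\begin{definition}\label{def_prec}
A family of profiles is \emph{admissible} if it is bounded in $C^m(\TT^d)$ for every $m$ and takes values in some interval $[\varrho_-,\varrho_+]\subset(0,\infty)$. Given such a family, $\cM$ is the set of laws of $\eta_s$, where $s\ge0$ and $\eta_0\sim\nu_\rho$ with $\rho$ in the family.

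Let $X$ be a function of a configuration or of a path, and let $b>0$ be deterministic. Both may depend on $N$ and on further parameters. We write $X\prec b$, or $X=O_\prec(b)$, if for every admissible family, $\ve>0$, and $q<\infty$,
\[
\|X\|_q\le c\,N^\ve b
\]
uniformly in $N$, in the parameters, and in the initial law in $\cM$. An event has \emph{overwhelming probability} if, with the same uniformity, its complement has probability $O(N^{-q})$ for every $q$.
\end{definition}

Bounds in the sense of $\prec$ can be multiplied, summed, and integrated. The set $\cM$ is preserved by the dynamics, and its elements lie stochastically between $\nu_{\varrho_-}$ and $\nu_{\varrho_+}$. We always take $N$ large.

An \emph{environment} is a measurable function $\omega(s,x)\in[a_-,a_+]$ of time and of $x\in\Z^d$. Functions on $\TT^d_N$ are extended periodically. The walk $X$ in $\omega$ has generator $\omega(s,x)\dl$. We write $\bE_{s,x}$ for its expectation and $\sS_{s,t}\phi(x)=\bE_{s,x}\phi(X_t)$. It is a martingale with unit steps and bounded rates. Hence, for all $b>0$ and $\ell\ge1$,
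\begin{equation}\label{tail}
\bE_{s,x}\exp\Big(b\sup_{s\le u\le s+\ell^2}|X_u-x|/\ell\Big)\le c_b.
\end{equation}

\begin{thm}\label{thm_cited}
\begin{enumerate}[(i)]
\item \textup{(Kuo and Trudinger \cite{KT}; in continuous time, Deuschel and Guo \cite{DG}.)} There are $\alpha\in(0,1)$ and $c$, depending only on $d$ and $a_\pm$, such that in every environment
\[
|\sS_{s,t}\phi(x)-\sS_{s,t}\phi(y)|\le c\,\big(|x-y|/\sqrt{t-s}\big)^\alpha\|\phi\|_\infty.
\]
\item \textup{(Deuschel, Guo, and Ram\'irez \cite{DGR}.)} Let $\omega$ be random, and stationary and ergodic under the space-time shifts. Then, for almost every $\omega$, the walk from $(0,0)$ is such that $X_\tau/\sqrt\tau$ converges in law as $\tau\to\infty$ to a centered Gaussian vector with a deterministic covariance.
\end{enumerate}
\end{thm}

In both parts, the case $d=1$ is contained in the case $d=2$ by adding a coordinate on which $\omega$ does not depend.

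We now add particles. For $\bx\in(\TT^d_N)^k$ let $I_i=\{j<i:x_j=x_i\}$, and let
\[
\cL_k=\cL+\sum_{i=1}^ka\big(\eta(x_i)+|I_i|\big)\,\dl_{x_i}.
\]
This generates a process $(\eta,X^1,\dots,X^k)$ in which $\eta$ is a zero range process. Given the paths of $\eta,X^1,\dots,X^{i-1}$, the particle $X^i$ is the walk in the environment $a(\eta+\delta_{X^1}+\dots+\delta_{X^{i-1}})$.

\begin{lem}\label{lem_comm}
The process $\eta+\delta_{X^1}+\dots+\delta_{X^k}$ is a zero range process. Moreover,
\begin{equation}\label{comm}
D_\bx\cL U=\cL_kD_\bx U+\sum_{i=1}^k\sum_{B\subsetneq I_i}c_{i,B}\,\big(\dl_{x_i}D_{\bx\setminus I_i}U\big)\big(\eta+|B|\delta_{x_i}\big),
\end{equation}
where $|c_{i,B}|\le a_+$, and $\bx\setminus I_i$ is $\bx$ with the entries indexed by $I_i$ removed.
\end{lem}

\begin{proof}
For $A\subset\{1,\dots,k\}$ let $U_A(\eta,\bx)=U(\eta+\sum_{i\in A}\delta_{x_i})$. Since $g(j+n)=g(j)+a(j)+\dots+a(j+n-1)$,
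\[
(\cL U)_A=\cL U_A+\sum_ia\big(\eta(x_i)+|A\cap I_i|\big)\dl_{x_i}U_A,
\]
where the terms with $i\notin A$ vanish. For $A=\{1,\dots,k\}$ this is the first claim. For the second, multiply by $(-1)^{k-|A|}$ and sum over $A$, first with $B=A\cap I_i$ fixed. This gives \eqref{comm} with
\[
c_{i,B}=(-1)^{|I_i\setminus B|}\big(a(\eta(x_i)+|B|)-a(\eta(x_i)+|I_i|)\big).\qedhere
\]
\end{proof}

\begin{lem}\label{lem_h}
For $\pi\in\cM$ let $h_x(\eta)=g(\eta(x)+1)\pi(\eta+\delta_x)/\pi(\eta)$. Then, for every $\eta$,
\begin{equation}\label{h}
\Phi(\varrho_-)\le h_x(\eta)\le\Phi(\varrho_+),\qquad|h_x(\eta)-h_y(\eta)|\le c\,(|x-y|/N)^{\alpha/2}.
\end{equation}
Consequently, for the norms under $\pi$,
\begin{equation}\label{shift}
\|U(\cdot+\delta_x)\|_q+\|\sg_xU\|_q\le c_q\|U\|_{2q}.
\end{equation}
\end{lem}

\begin{proof}
Let $\pi$ be the law at time $s$ of the process started from $\nu_\rho$, and let $\phi(x)=\Phi(\rho(x/N))$. Take densities with respect to the equilibrium with $\Phi(\varrho)=1$. The density $\psi_0$ of $\nu_\rho$ is proportional to $\prod_x\phi(x)^{\eta(x)}$, and by reversibility that of $\pi$ is $\psi=e^{s\cL}\psi_0$. By Lemma~\ref{lem_comm},
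\[
h_x(\eta)=\frac{\psi(\eta+\delta_x)}{\psi(\eta)}=\frac{\E_\eta[\psi_0(\eta_s)\,\sS_{0,s}\phi(x)]}{\E_\eta[\psi_0(\eta_s)]},
\]
where $\sS$ belongs to the environment $a(\eta)$. So it suffices to prove \eqref{h} for $\sS_{0,s}\phi$. The first bound is clear. The second follows from Theorem~\ref{thm_cited}(i) if $s\ge N|x-y|$, and from $|\sS_{0,s}\phi-\phi|\le c\sqrt s/N$ otherwise. Finally, \eqref{shift} follows from the identity $E_\pi[\sg_xU]=E_\pi[h_xU]$, the Cauchy--Schwarz inequality, and the moment bounds for $g(\eta(x))$.
\end{proof}

\section{The Hamiltonian formulation of \eqref{DK}}\label{sec_ham}

In this section we construct the limits of the conditional cumulants. Consider \eqref{Ham} on $[t,T]$, with a given positive smooth profile $\rho$ at time $t$. At order zero, $\rho^{(0)}$ solves $\partial_s\rho^{(0)}=\Delta\Phi(\rho^{(0)})$, which is uniformly parabolic by the maximum principle. The coefficients $p^{(1)},\rho^{(1)},p^{(2)},\rho^{(2)},\dots$ are then found in this order from
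\[
\partial_sp^{(n)}+\Phi'(\rho^{(0)})\Delta p^{(n)}=\dots,\qquad\partial_s\rho^{(n)}-\Delta\big(\Phi'(\rho^{(0)})\rho^{(n)}\big)=\dots,
\]
whose right-hand sides involve only earlier coefficients. The same recursion applies under \eqref{bc}.

By classical parabolic theory \cite{LSU}, each coefficient exists, is unique, and is smooth between the times $t_j$. It depends smoothly on parameters, with bounds that are uniform over admissible families. In particular, the hydrodynamic flow maps admissible families to admissible families.

Denote the formal solution by $(\rho^\lambda,p^\lambda)$, and define
\begin{align*}
U(t,\rho)=\sum_{n\ge1}\lambda^nU_n(t,\rho)&:=\lambda\sum_{t_j\ge t}\int_{\TT^d}f_j\,\rho^\lambda(t_j)-\int_t^T\!\!\int_{\TT^d}\Phi(\rho^\lambda)|\nabla p^\lambda|^2,\\
P(t,\rho)=\sum_{n\ge1}\lambda^nP_n(t,\rho)&:=p^\lambda(t).
\end{align*}

\begin{lem}\label{lem_HJ}
For smooth $\psi$ we have
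\begin{equation}\label{envelope}
\partial_\theta U(t,\rho+\theta\psi)\big|_{\theta=0}=\int_{\TT^d}P(t,\rho)\,\psi,\qquad\partial_\lambda U(t,\rho)=\sum_{t_j\ge t}\int_{\TT^d}f_j\,\rho^\lambda(t_j).
\end{equation}
Let $\rho_s$ be the hydrodynamic solution with $\rho_t=\rho$. Then
\begin{equation}\label{rec}
U_n(t,\rho)=\mathbf 1_{\{n=1\}}\sum_{t_j\ge t}\int_{\TT^d}f_j\,\rho_{t_j}+\sum_{i=1}^{n-1}\int_t^T\!\!\int_{\TT^d}\Phi(\rho_s)\,\nabla P_i(s,\rho_s)\cdot\nabla P_{n-i}(s,\rho_s)\dd s.
\end{equation}
\end{lem}

\begin{proof}
By the first equation in \eqref{Ham}, $U$ is the value at $(\rho^\lambda,p^\lambda)$ of the action
\begin{equation}\label{action}
\lambda\sum_{t_j\ge t}\int_{\TT^d}f_j\,\rho(t_j)+\int_t^T\Big(\cH(\rho,p)-\int_{\TT^d}p\,\partial_s\rho\Big)\dd s.
\end{equation}
Differentiate with respect to a parameter and integrate by parts in time. The interior terms and the terms at the times $t_j$ cancel by \eqref{Ham}. What remains is the explicit dependence on $\lambda$ and the boundary terms at time $t$. This gives \eqref{envelope}, and $\partial_tU=-\cH(\rho,P)$ for $t\ne t_j$. Therefore
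\[
\frac{\mathrm d}{\mathrm ds}U(s,\rho_s)=-\int_{\TT^d}\Phi(\rho_s)|\nabla P(s,\rho_s)|^2\quad\text{for }s\ne t_j.
\]
Together with $U(t_j,\rho)=U(t_j+,\rho)+\lambda\int f_j\rho$, this proves \eqref{rec}.
\end{proof}

\begin{remark}\label{rem3}
Take $t=0$ in \eqref{action} and add
\[
\int_{\TT^d}\big(\log Z(\Phi(\rho_0)e^{p(0)})-\log Z(\Phi(\rho_0))-p(0)\rho(0)\big).
\]
The solution of \eqref{Ham} and \eqref{bc} is a critical point of the sum, so the critical value is $\sum_n\Lambda_n\lambda^n/n!$. Evaluating at $(\rho^{(0)}+\lambda\rho^{(1)},\lambda p^{(1)})$ instead changes the value by $O(\lambda^4)$. The coefficient of $\lambda^3$ gives Example~\ref{ex3}.
\end{remark}

\section{Kernel estimates for the added particles}\label{sec_kernel}

This section is split into three parts. Section~\ref{sec_one} gives a deterministic criterion under which a kernel bound passes from one scale to the next. Section~\ref{sec_good} verifies the criterion for the zero range process, and Section~\ref{sec_iter} iterates it. For $\ell\ge1$ let
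\[
\Gamma_\ell(z)=\ell^{-d}\exp(-|z|/\ell).
\]
By \eqref{tail}, in every environment,
\begin{equation}\label{crude}
\sS_{s,t}\Gamma_\ell\le c\,(\ell'/\ell)^d\,\Gamma_{\ell'}\quad\text{if }1\le\ell\le\ell'\text{ and }t-s\le\ell'^2.
\end{equation}
Our task is to remove the factor $(\ell'/\ell)^d$.

\subsection{A deterministic estimate at one scale}\label{sec_one}

The first lemma is the lattice form of the Alexandrov--Krylov estimate (compare \cite{KT,DGR}). We include the short proof.

\begin{lem}\label{lem_abp}
Let $B=\{z\in\Z^d:|z|\le R\}$ with $R\ge1$, let $\psi\ge0$ be bounded and measurable, and let $\zeta$ be the exit time from $B$. Then
\[
\bE_{s,x}\int_s^{t\wedge\zeta}\psi(u,X_u)\dd u\le c\Big(R^d\int_s^t\sum_{z\in B}\psi(u,z)^{d+1}\dd u\Big)^{\frac1{d+1}}.
\]
\end{lem}

\begin{proof}
Let $W(u,z)$ be the left-hand side with starting point $(u,z)$, and let $M$ be its maximum over $[s,t]\times B$. Then $-\partial_uW-\omega\dl W=\psi$ in $B$, and $W=0$ outside $B$ and at time $t$.

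For $v\in\R^d$ with $|v|\le M/(8R)$, consider the maximum of $W(u,z)-v\cdot z$ over $|z|\le R+1$. This is a Lipschitz function of $u$. It is at least $3M/4$ at some time and at most $M/4$ at time $t$. While it exceeds $M/4$, it is attained at some $z\in B$, and then $v$ lies in the box
\[
Q(u,z)=\prod_{i=1}^d\big[W(u,z+e_i)-W(u,z),\;W(u,z)-W(u,z-e_i)\big].
\]
Hence
\[
M/2\le\int_s^t\sum_{z\in B}\mathbf 1_{\{v\in Q(u,z)\}}(-\partial_uW)_+\dd u.
\]
If $Q$ is nonempty, then $\dl W\le0$ and $|Q|\le(-\dl W)^d$. If also $\partial_uW<0$, then both $-\partial_uW$ and $-\omega\dl W$ are at most $\psi$. Integrating over $v$ gives $M^{d+1}R^{-d}\le c\int\sum\psi^{d+1}$.
\end{proof}

For $\tau\ge1$ let
\[
A_\tau(u,z)=\frac1\tau\,\bE_{u,z}\int_u^{u+\tau}\omega(v,X_v)\dd v.
\]

\begin{lem}\label{lem_step}
There is a constant $c_0\ge1$, depending only on $d$ and $a_\pm$, with the following property. For every $L\ge2$ there are $K\ge1$ and $\delta>0$, and for every $\tau$ a number $r_0(L,\tau)$, such that the following holds for $r\ge r_0$ and $t=s+r^2-(r/L)^2$. If, for some $\bar a\in[a_-,a_+]$,
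\[
\int_s^t\sum_{|z|\le Kr}|A_\tau(u,z)-\bar a|\dd u\le\delta r^{d+2},
\]
then $\sS_{s,t}\Gamma_{r/L}\le c_0\Gamma_r$.
\end{lem}

\begin{proof}
By \eqref{tail}, $\sS_{s,t}\Gamma_{r/L}(x)\le cL^dr^{-d}\exp(-2|x|/r)$. This is at most $\Gamma_r(x)$ if $|x|\ge K_1r$, for some $K_1=K_1(L)$. So let $|x|\le K_1r$.

Write $X_t=x+Y_\sigma$, where $Y$ is the walk with generator $\dl$ and $\sigma=\int_s^t\omega(u,X_u)\dd u$ is a stopping time for $Y$. For $o\in[0,\tau)$ and $s_i=s+o+i\tau$, the variables
\[
\int_{s_i}^{s_{i+1}}\omega(u,X_u)\dd u-\tau A_\tau(s_i,X_{s_i})
\]
are martingale differences bounded by $a_+\tau$. Summing over $i$ and averaging over $o$ gives, for $r^2\ge\tau$,
\[
\bE_{s,x}\Big|\sigma-\int_s^tA_\tau(u,X_u)\dd u\Big|\le c\sqrt\tau\,r.
\]
Let $\bar\sigma=\bar a(t-s)$. By Lemma~\ref{lem_abp} with $R=Kr$, and by \eqref{tail},
\[
\bE|Y_\sigma-Y_{\bar\sigma}|^2=2d\,\bE|\sigma-\bar\sigma|\le cr^2\Big(\frac{\sqrt\tau}r+e^{-(K-K_1)}+K\delta^{\frac1{d+1}}\Big).
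\]
The function $\Gamma_{r/L}$ has Lipschitz constant $(L/r)^{d+1}$. Choosing first $K$, then $\delta$, and then $r_0\ge L\sqrt\tau$, we obtain
\[
\sS_{s,t}\Gamma_{r/L}(x)\le\bE\,\Gamma_{r/L}(x+Y_{\bar\sigma})+r^{-d}e^{-K_1}.
\]
The last term is at most $\Gamma_r(x)$. Since $\bar\sigma$ is comparable to $r^2$, the law of $Y_{\bar\sigma}$ is bounded by $c\Gamma_r$. Also $\sum_z\Gamma_{r/L}(z)\exp(|z|/r)\le c$. So the first term is at most $c\Gamma_r(x)$, with $c$ independent of $L$.
\end{proof}

\subsection{Homogenization at mesoscopic scales}\label{sec_good}

Let $\hat A_\tau$ be defined like $A_\tau$ for the walk that runs backward in time through $\omega$. Let
\[
\cD^\omega_{\tau,\bar a}(u,z)=|A_\tau(u,z)-\bar a|+|\hat A_\tau(u+\tau,z)-\bar a|.
\]
This is bounded, and depends only on $\omega$ during $[u,u+\tau]$. Couple the walks in two environments so that they jump together for as long as possible. They separate at a bounded rate, and only where the environments differ. With \eqref{tail} this gives
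\begin{equation}\label{stab}
\big|\cD^\omega_{\tau,\bar a}-\cD^{\omega'}_{\tau,\bar a}\big|(u,z)\le c_\tau\int_u^{u+\tau}\sum_{z'}\exp(-|z-z'|)\,\mathbf 1_{\{\omega\ne\omega'\}}(v,z')\dd v.
\end{equation}
A \emph{$k$-modification} is an environment on $\TT^d_N$ which at each time differs from $a(\eta)$ at no more than $k$ sites.

\begin{prop}\label{prop_good}
Fix $\ve,\delta>0$, $K\ge1$, $k\in\N$, and an admissible family. There is a finite set of pairs $(\tau,\bar a)$ with the following property. Uniformly in $s\ge0$, $y$, and $r\in[N^\ve,N^{1-\ve}]$, with overwhelming probability one of these pairs satisfies
\[
\int_s^{s+r^2}\sum_{|z-y|\le Kr}\cD^\omega_{\tau,\bar a}(u,z)\dd u\le\delta r^{d+2}\quad\text{for every $k$-modification }\omega.
\]
\end{prop}

\begin{proof}
We may take $s=0$ and $y=0$. Let $\delta'=\delta/(7(3K)^d)$.

\textbf{Independent blocks.} Fix a time $u$ and a cube $C$ of side $m$. Let $\eta^C$ start at time $u$ from $\eta_u\mathbf 1_C$, use the same Poisson processes as $\eta$, and lose the particles that leave $C$. Then $\eta^C\le\eta$. During $[u,u+\tau]$, the mass of $\eta-\eta^C$ in $C$ is at most the number $J_C(u)$ of jumps of $\eta$ into $C$ in that interval. Let
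\[
Z_C(u)=m^{-d}\sum_{z\in C}\cD^{a(\eta^C)}_{\tau,\bar a}(u,z),
\]
where $\eta^C$ is extended by zero to $\Z^d$. This depends only on $\eta_u$ in $C$ and on the Poisson processes in $C$ after time $u$. By \eqref{stab},
\begin{equation}\label{block}
\Big|m^{-d}\sum_{z\in C}\cD^{a(\eta)}_{\tau,\bar a}(u,z)-Z_C(u)\Big|\le c_\tau\big(m^{-1}+m^{-d}J_C(u)\big).
\end{equation}

\textbf{The choice of parameters.} Let $\varrho\in[\varrho_-/2,2\varrho_+]$. The zero range process on $\Z^d$ started from $\nu_\varrho$ is the increasing limit of the $\eta^C$ as $C\uparrow\Z^d$, and it is stationary and reversible \cite{And,KL}. It is an equivariant function of independent, identically distributed variables attached to the sites, so it is ergodic under spatial shifts. We have $A_\tau(0,0)=\bE_{0,0}|X_\tau|^2/(2d\tau)$. Therefore Theorem~\ref{thm_cited}(ii), \eqref{tail}, and reversibility give $\bar a\in[a_-,a_+]$ and $\tau$ with $\E\,\cD^{a(\eta)}_{\tau,\bar a}\le\delta'$ for this process.

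Let $c_1=4d\,\Phi(2\varrho_+)$, so that $\E J_C\le\frac12c_1\tau m^{d-1}$. Choose $m$ so large that the right-hand side of \eqref{block}, with $c_1\tau m^{d-1}$ in place of $J_C$, is at most $\delta'$. Then $Z_C$ has mean at most $2\delta'$ under $\nu_\varrho$. By continuity there is $\beta>0$ such that its mean under $\nu_{\varrho'}$ is at most $3\delta'$ whenever $|\varrho'-\varrho|\le3\beta$.

Cover $[\varrho_-/2,2\varrho_+]$ by finitely many intervals $(\varrho_i-\beta_i,\varrho_i+\beta_i)$ obtained in this way, with parameters $\tau_i,\bar a_i,m_i$. For each $i$, take the cubes of side $m_i$ in a fixed tiling that meet $\{|z|\le Kr\}$. Let $\bar Z_i(u)$ and $\bar J_i(u)$ be the averages of $Z_C(u)$ and $J_C(u)$ over these cubes.

\textbf{The local density.} We return to the process with initial law in $\cM$. Let $R=r\log N$ and $B=\{|z|\le R\}$. Let $\varrho(u)=\sum_zb(z)\eta_u(z)$, where $b$ is a smooth nonnegative bump of scale $R$, supported in $B$, with sum one. For each fixed $u\in[0,r^2]$, with overwhelming probability,
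\begin{equation}\label{easy}
\varrho(0),\ \frac1{|B|}\sum_{z\in B}\eta_u(z)\in[\varrho_-/2,2\varrho_+],\qquad|\varrho(u)-\varrho(0)|\le\min_i\beta_i,\qquad\bar J_i(u)\le c_1\tau_im_i^{d-1}.
\end{equation}
The first claim follows from stochastic domination and Chernoff's bound. The same tools, with Jensen's inequality in time, show that a space-time average of $g(\eta)$ with spatial weights $O(r^{-d})$ is at most $\Phi(2\varrho_+)$ with overwhelming probability. Hence the drift in $\varrho(u)-\varrho(0)$ is $O(r^2/R^2)$, and its martingale part has bracket and jumps $O(R^{-d})$. Likewise the compensator of $\bar J_i$ is at most $\frac12c_1\tau_im_i^{d-1}$, and its martingale part has bracket and jumps $O(r^{-d})$. Bernstein's inequality for martingales gives the other two claims.

\textbf{Comparison with equilibrium.} Consider the event
\[
\mathcal E=\big\{|\varrho(u)-\varrho_i|\le2\beta_i,\ \ \bar Z_i(u)>4\delta'\big\}.
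\]
It depends only on $\eta_u$ in $B$ and on the Poisson processes after time $u$. Suppose first that $\eta_u$ has law $\nu_{\varrho'}$ in $B$, with $\varrho'\in[\varrho_-/2,2\varrho_+]$. Then $\mathcal E$ has probability at most $2\exp(-r^d/c)$. This is Hoeffding's inequality for $\bar Z_i$ if $|\varrho'-\varrho_i|\le3\beta_i$, and Chernoff's bound for $\varrho(u)$ otherwise.

Now condition the true law of $\eta_u$ on the configuration outside $B$ and on the number $n$ of particles in $B$, where $\varrho'=n/|B|\in[\varrho_-/2,2\varrho_+]$. Consider its density with respect to $\nu_{\varrho'}$ conditioned on $n$ particles. Moving one particle from $x$ to $x'$ within $B$ multiplies this density by a ratio $h_{x'}/h_x$. Any two configurations are joined by at most $n$ such moves. By \eqref{h}, the density is therefore at most
\[
\exp\big(cn(R/N)^{\alpha/2}\big)=\exp(o(r^d)).
\]
By the local central limit theorem, $\nu_{\varrho'}$ gives probability at least $|B|^{-1/2}/c$ to having $n$ particles in $B$. So $\mathcal E$ has conditional probability at most $\exp(-r^d/(2c))$, and it fails with overwhelming probability.

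\textbf{Conclusion.} Let $i$ be the first index with $|\varrho(0)-\varrho_i|\le\beta_i$. Combine \eqref{block}, \eqref{easy}, and the last step. For each fixed $u$, with overwhelming probability, the average of $\cD^{a(\eta)}_{\tau_i,\bar a_i}(u,\cdot)$ over the union of the cubes is at most $5\delta'$. Since $\cD$ is bounded, Fubini's theorem and Markov's inequality show that the average over space and time is at most $6\delta'$ with overwhelming probability. The cubes contain at most $(3Kr)^d$ sites. Finally, by \eqref{stab}, passing to a $k$-modification changes the integral by at most $ckr^2=o(r^{d+2})$.
\end{proof}

\subsection{Estimates for the kernel and its differences}\label{sec_iter}

Let $G_k(\theta,\bx,\by)$ be the probability, conditional on the path of $\eta$, that $(X^1,\dots,X^k)$ started from $\bx$ at time $0$ is at $\by$ at time $\theta$. We write $\partial^0$ for the identity, $\partial^1$ for any $\dn_e$, and $\partial^2$ for $\dl$. On $\TT^d_N$, distances are measured on the torus.

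\begin{prop}\label{prop_kernel}
For $k\ge1$, $j\in\{0,1,2\}$, $0\le\theta\le TN^2$, and $\ell=\sqrt{1+\theta}$,
\[
\partial^j_{x_k}G_k(\theta,\bx,\by)\prec\ell^{-j}\prod_{i=1}^k\Gamma_\ell(x_i-y_i).
\]
\end{prop}

\begin{proof}
Fix a small $\ve>0$. In expressions $N^{c\ve}$ the constant $c$ is independent of $\ve$. Choose $L\ge2$ with $c_0\le L^\ve$, and take $K$ and $\delta$ from Lemma~\ref{lem_step}. We work on the event that Proposition~\ref{prop_good} holds at every center, for every $r=L^i\in[N^\ve,N^{1-\ve}]$ with $r^2\le\theta$, and for $s\in\{0,\theta-r^2\}$. This event has overwhelming probability.

Let $\omega$ be a $k$-modification. For sites $x$ and $y$ let $W$ and $\hat W$ solve
\[
\partial_uW+\omega\dl W=0,\quad W(\theta)=\mathbf 1_{\{y\}},\qquad\qquad\partial_u\hat W=\omega\dl\hat W,\quad\hat W(0)=\mathbf 1_{\{x\}}.
\]
Thus $W(0,x)$ is the transition probability from $(0,x)$ to $(\theta,y)$.

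\textbf{The upper bound.} We first work on $\Z^d$. By \eqref{tail}, $W(u)\le c\Gamma_1(\cdot-y)$ for $\theta-u\le1$. Pass successively from time $\theta-L^{2i-2}$ to time $\theta-L^{2i}$. When $L^i\in[N^\ve,N^{1-\ve}]$ we use Lemma~\ref{lem_step}, and these steps cost at most $N^{\ve}$ in total. For the other steps, and for the last incomplete one, we use \eqref{crude}. There are at most $2\ve\log_LN+c$ of these, so they cost $N^{c\ve}$. Hence
\[
W(u)\le N^{c\ve}\,\Gamma_{\sqrt{1+\theta-u}}(\cdot-y)\quad\text{for all }u\in[0,\theta].
\]
The same argument for the backward walk gives $\hat W(u)\le N^{c\ve}\Gamma_{\sqrt{1+u}}(\cdot-x)$. We now periodize, and let $W$ and $\hat W$ denote the solutions on the torus. Since $\ell\le cN$, we get for the counting measure
\begin{equation}\label{l2}
\|W(u)\|_\infty+\|W(u)\|_2^2\le N^{c\ve}\ell^{-d}\ \ (u\le\tfrac34\theta),\qquad\|\hat W(u)\|_2^2\le N^{c\ve}\ell^{-d}\ \ (u\ge\tfrac14\theta).
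\end{equation}

\textbf{The differences.} Let $\theta\ge1$, and let $\mathcal Q(v)=-\sum_zv\dl v$, so that $0\le\mathcal Q(v)\le\|v\|_2\|\dl v\|_2$. Then
\[
\frac{\mathrm d}{\mathrm du}\mathcal Q(W)=2\sum_z\omega(\dl W)^2\ge2a_-\frac{\mathcal Q(W)^2}{\|W\|_2^2}.
\]
Integrating over $[\theta/2,3\theta/4]$ and using \eqref{l2} gives $\mathcal Q(W(\theta/2))\le N^{c\ve}\ell^{-d-2}$. The same holds for $\hat W(\theta/2)$, by integrating over $[\theta/4,\theta/2]$. Next,
\[
\frac{\mathrm d}{\mathrm du}\sum_z\hat W\,\dl W=\sum_z\omega\,\dl\hat W\,\dl W-\sum_z\dl\hat W\,\omega\,\dl W=0.
\]
Compare the times $0$ and $\theta/2$, and use the Cauchy--Schwarz inequality for $\mathcal Q$. This gives $|\dl W(0,x)|\le N^{c\ve}\ell^{-d-2}$ for every $x$.

For the gradient, write $v=e^{\ell^2\dl}v-\int_0^{\ell^2}e^{s\dl}\dl v\dd s$. The gradient bound for the lattice heat semigroup gives $\|\dn_ev\|_\infty\le c(\ell^{-1}\|v\|_\infty+\ell\|\dl v\|_\infty)$. We conclude that
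\[
|\partial^jW(0,x)|\le N^{c\ve}\ell^{-d-j}\quad\text{for }j=0,1,2.
\]
This is trivial for $\theta\le1$. By \eqref{tail} we also have $|\partial^jW(0,x)|\le c_b\exp(-b|x-y|/\ell)$ in every environment. Take $b=1/\ve$ and the geometric mean of the two bounds with weights $1-\ve$ and $\ve$. This gives
\begin{equation}\label{one}
|\partial^jW(0,x)|\le N^{c\ve}\ell^{-j}\,\Gamma_\ell(x-y).
\end{equation}
Outside our event, \eqref{one} still holds with $cN^{d+2}$ in place of $N^{c\ve}$.

\textbf{Several particles.} Condition on the paths of $X^1,\dots,X^{k-1}$, whose law does not depend on $x_k$. Then $X^k$ is the walk in a $k$-modification, so \eqref{one} applies to it. We then remove $X^{k-1},\dots,X^1$ in turn, using \eqref{one} with $j=0$. The exceptional event is negligible in every $L^q$, and $\ve$ was arbitrary.
\end{proof}

\section{A priori estimates for the conditional cumulants}\label{sec_apriori}

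We now introduce a class of functionals which is preserved by the recursion for the cumulants. For $\bx\in(\TT^d_N)^k$ and $\ell\ge1$ let
\[
\cT_\ell(\bx)=\sum_{\text{trees on }\{1,\dots,k\}}\ \prod_{\text{edges }\{i,j\}}(\ell+|x_i-x_j|)^{-d},\qquad\cT=\cT_1.
\]
For $k=1$ this equals one.

\begin{lem}\label{lem_tree}
\begin{enumerate}[(i)]
\item Repeating an entry of $\bx$ does not decrease $\cT(\bx)$. For $A\subset\{1,\dots,k\}$ we have $\cT(z,\bx_A)\cT(z,\bx_{A^c})\le\cT(z,\bx)$.
\item For $k\ge1$ we have $\sum_z\cT(z,\bx)\prec\cT(\bx)$ and $\sum_\bx\cT(z,\bx)\prec1$.
\item For $k\ge1$ we have $\sum_\by\cT(\by)\prod_i\Gamma_\ell(x_i-y_i)\prec\cT_\ell(\bx)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), attach the repeated entry as a leaf, or glue two trees at $z$.

The other parts use $\sum_z(1+|z|)^{-d}\le c\log N$. For the first claim in (ii), fix a tree and let $x_i$ be the closest to $z$ among the neighbors of $z$ in the tree. Every other neighbor satisfies $|x_i-x_j|\le2|z-x_j|$, so it can be attached to $x_i$ instead, at a bounded cost. Then $z$ is a leaf and can be summed. The second claim follows by summing leaves one at a time.

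For (iii), we claim that for every $q\ge0$,
\[
\sum_y\frac{\Gamma_\ell(x-y)(1+|x-y|/\ell)^q}{(1+|y-y'|)^{d}}\le\frac{c_q\log N}{(\ell+|x-y'|)^{d}}\le c_q\log N\,\frac{(1+|x'-y'|/\ell)^d}{(\ell+|x-x'|)^{d}}.
\]
The first inequality is clear for the part of the sum where $|y-y'|\ge(\ell+|x-y'|)/2$. On the rest, $|x-y|\ge(|x-y'|-\ell)/2$, so the numerator is at most $c_q(\ell+|x-y'|)^{-d}$. The second is the triangle inequality. Applying this to the leaves of a tree, one at a time, proves (iii).
\end{proof}

\begin{definition}
A functional $V(\eta)$ is \emph{extensive} if $D_\bx V\prec\cT(\bx)$ for every $k\ge1$. A family $(v_z(\eta))_{z\in\TT^d_N}$ is \emph{localized} if $D_\bx v_z\prec\cT(z,\bx)$ for every $k\ge0$.
\end{definition}

By \eqref{shift} and Lemma~\ref{lem_tree}(i), to show that $v_z$ is localized it suffices to consider those $\bx$ with no entry equal to $z$.

\begin{lem}\label{lem_alg}
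If $V$ is extensive, then $D_zV$ is localized. If $v_z$ and $v'_z$ are localized, then $v_zv'_z$ and $\sg_zv_z$ are localized, and $\sum_zv_z$ is extensive.
\end{lem}

\begin{proof}
The first claim is the definition. For products, use the Leibniz rule
\[
D_\bx(vv')(\eta)=\sum_{A}D_{\bx_A}v(\eta)\;D_{\bx_{A^c}}v'\Big(\eta+\sum_{i\in A}\delta_{x_i}\Big)
\]
with \eqref{shift} and Lemma~\ref{lem_tree}(i). The operator $\sg_z$ commutes with $D_x$ for $x\ne z$, and is controlled by \eqref{shift}. The last claim follows from Lemma~\ref{lem_tree}(ii).
\end{proof}

The next proposition is the main regularity estimate. From now on,
\[
\gamma_N=N^{-\min(d,2)}.
\]

\begin{prop}\label{prop_reg}
Let $V(s)$ be piecewise continuous in $s\in[0,T]$ and extensive uniformly in $s$, and let $u(t)=\int_t^Te^{N^2(s-t)\cL}V(s)\dd s$. Then, uniformly in $t$, for $1\le i\le k$ and $j\in\{0,1,2\}$,
\begin{equation}\label{reg1}
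N^j\partial^j_{x_i}D_\bx u(t)\prec\cT(\bx).
\end{equation}
Furthermore,
\begin{equation}\label{reg2}
D_xD_yu(t)\prec\gamma_N,\qquad N\partial^1_xD_xD_yu(t)\prec N^{-1}(1+|x-y|)^{1-d}.
\end{equation}
\end{prop}

\begin{proof}
We prove by induction on $k\ge1$ that
\begin{equation}\label{reg}
\partial^j_{x_i}D_\bx u(t)\prec N^{-2}\int_1^{cN}\ell^{1-j}\,\cT_\ell(\bx)\dd\ell.
\end{equation}
This implies \eqref{reg1} because $\cT_\ell\le\cT$. For $k=2$ it implies \eqref{reg2} by computing the integral.

Apply $D_\bx$ to $\partial_tu+N^2\cL u=-V$. By \eqref{comm}, the function $w(t,\eta,\bx)=D_\bx u(t,\eta)$ solves
\[
\partial_tw+N^2\cL_kw=-S,\qquad w(T)=0,
\]
where $S$ is $D_\bx V$ plus $N^2$ times the double sum in \eqref{comm}. The double sum is empty for $k=1$, and otherwise involves only differences of order less than $k$. The induction hypothesis with $j=2$, together with \eqref{shift} and Lemma~\ref{lem_tree}(i), gives $S(t,\cdot,\bx)\prec\cT(\bx)$. By Dynkin's formula,
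\[
w(t,\eta,\bx)=N^{-2}\int_0^{N^2(T-t)}\sum_\by\E_\eta\big[G_k(\theta,\bx,\by)\,S(t+N^{-2}\theta,\eta_\theta,\by)\big]\dd\theta.
\]
Apply $\partial^j_{x_k}$ and take the $L^q$ norm under a law in $\cM$. The law of $\eta_\theta$ is again in $\cM$. So Jensen's and H\"older's inequalities and Proposition~\ref{prop_kernel} show that the summand is $O_\prec(\ell^{-j}\cT(\by)\prod_i\Gamma_\ell(x_i-y_i))$, where $\ell=\sqrt{1+\theta}$. Lemma~\ref{lem_tree}(iii) and $\mathrm d\theta=2\ell\dd\ell$ give \eqref{reg} for $i=k$. Since $D_\bx u$ and $\cT_\ell$ are symmetric in $\bx$, it holds for all $i$.
\end{proof}

Let $H_j(\eta)=\sum_xf_j(x/N)\eta(x)$, and define
\[
\Psi(t,\eta)=\log\E_\eta\exp\Big(\lambda\sum_{t_j\ge t}H_j(\eta_{N^2(t_j-t)})\Big)=\sum_{n\ge1}\lambda^nu_n(t,\eta),
\]
where the last sum is the Taylor series at $\lambda=0$. Thus $n!\,u_n(0,\eta_0)=\kappa_n(F_N\,|\,\eta_0)$. The sum in the exponent is bounded by $c|\eta|$, so for all real $\lambda$ and $n\ge1$,
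\begin{equation}\label{growth}
|\partial_\lambda^n\Psi|\le c_n|\eta|^n.
\end{equation}
For fixed $N$, this justifies the differentiations under expectations below.

\begin{prop}\label{prop_un}
For every $n\ge1$, the functional $u_n(t)$ satisfies \eqref{reg1} and \eqref{reg2}, uniformly in $t\in[0,T]$ and in $f_1,\dots,f_J$ in bounded subsets of $C^\infty(\TT^d)$.
\end{prop}

\begin{proof}
We have $\Psi(t_j)=\Psi(t_j+)+\lambda H_j$. Between the times $t_j$, the backward equation for $e^\Psi$ reads
\[
\partial_t\Psi+N^2\sum_{z,e}\sg_z\big(\exp(D_{z+e}\Psi-D_z\Psi)-1\big)=0.
\]
Let $v_{n,z,e}=N(D_{z+e}u_n-D_zu_n)$. The coefficient of $\lambda^n$ is
\begin{equation}\label{micro}
\partial_tu_n+N^2\cL u_n=-V_n,\qquad V_n=\sum_{m=2}^n\frac{N^{2-m}}{m!}\sum_{n_1+\dots+n_m=n}\ \sum_{z,e}\sg_z\Big(\prod_{i=1}^mv_{n_i,z,e}\Big).
\end{equation}

For $n=1$ we have
\[
u_1(t)=\sum_{t_j\ge t}\Big(H_j+\int_t^{t_j}e^{N^2(s-t)\cL}N^2\cL H_j\dd s\Big).
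\]
The linear functional $H_j$ satisfies \eqref{reg1} and \eqref{reg2}. The functional $N^2\cL H_j$ is a sum of the $g(\eta(x))$ with bounded coefficients, so it is extensive, and Proposition~\ref{prop_reg} applies.

Let $n\ge2$, and assume the claim for smaller indices. By \eqref{reg1} with $j=1$, the $v_{n_i,z,e}$ in \eqref{micro} are localized. So $V_n$ is extensive by Lemma~\ref{lem_alg}. Since $u_n$ is continuous in time and $u_n(T)=0$, Proposition~\ref{prop_reg} applies again.
\end{proof}

\section{Convergence of the cumulants}\label{sec_conv}

Section~\ref{sec_prod} collects estimates under product measures. Section~\ref{sec_cond} compares \eqref{micro} with \eqref{rec}, and Section~\ref{sec_full} accounts for the fluctuations of the initial state.

\subsection{Estimates under local equilibrium}\label{sec_prod}

In this subsection all norms are taken under $\nu_\rho$, uniformly over $\rho$ in an admissible family. Functionals may depend on $\rho$, and Lemma~\ref{lem_alg} holds in this setting with the same proof. We write $\partial_{\rho_x}$ for the derivative with respect to the value $\rho(x/N)$.

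\begin{lem}\label{lem_prod}
Let $W$, $v_z$, and $V$ have moments of all orders, and let $q\ge2$.
\begin{enumerate}[(i)]
\item $\|W-E_\rho W\|_q\le c_q\big(\sum_x\|D_xW\|_{2q}^2\big)^{1/2}$.
\item $|\partial_{\rho_x}E_\rho W-E_\rho D_xW|\le c\|D_xD_xW\|_8$, where only the measure is differentiated.
\item If $v_z$ is localized and $V$ is extensive, then for $k\ge1$, with the same convention,
\[
\sum_\bx|\partial_{\rho_{x_1}}\cdots\partial_{\rho_{x_k}}E_\rho v_z|\prec1,\qquad\sum_\bx|\partial_{\rho_{x_1}}\cdots\partial_{\rho_{x_k}}E_\rho V|\prec N^d.
\]
\item If $V$ is extensive and $D_xV\prec\sigma\le1$, then $\kappa_m(V)\prec N^d\sigma^2$ for $m\ge2$. In particular, joint cumulants of two or more extensive functionals are $O_\prec(N^d)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E^x$ integrate out $\eta(x)$, whose law we call $\nu$. Let $\eta^{x,j}$ be $\eta$ with $\eta(x)$ set to $j$. We have
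\[
|W(\eta)-W(\eta^{x,0})|^q\le\eta(x)^{q-1}\sum_{j<\eta(x)}|D_xW(\eta^{x,j})|^q.
\]
By \eqref{decay}, the mean of the right-hand side is at most $cE_\rho[(1+\eta(x))^{q-1}|D_xW|^q]$. Therefore
\begin{equation}\label{poin}
\|W-E^xW\|_q\le c_q\|D_xW\|_{2q}.
\end{equation}

(i) Order the sites, and let $d_xW$ be the martingale differences obtained by revealing them one by one. Then $\|d_xW\|_q\le\|W-E^xW\|_q$. Burkholder's inequality and \eqref{poin} give the claim.

(ii) We have $\partial_{\rho_x}E_\rho W=\chi^{-1}\mathrm{Cov}(\eta(x),W)$. So the difference in (ii) equals $\chi^{-1}\mathrm{Cov}(\eta(x),\tilde W)$, where $\tilde W=W-\eta(x)E^xD_xW$. Since $D_x\tilde W=D_xW-E^xD_xW$, two applications of \eqref{poin} finish the proof.

(iii) Let $\bx'$ list the distinct entries of $\bx$. The derivative of $E_\rho W$ is the mean of $W\prod_{x\in\bx'}Q_x(\eta(x))$, where each $Q_x$ is a polynomial with bounded coefficients and mean zero. So $W$ can be replaced by $\prod_{x\in\bx'}(1-E^x)W$. By \eqref{poin}, the derivative is at most $c\|D_{\bx'}W\|_{2^{k+1}}$ in absolute value. Now use Lemma~\ref{lem_tree}(i) and (ii).

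(iv) Define
\[
\mathsf b_xW(\eta)=\sum_{j>\eta(x)}\frac{\nu(j)}{\nu(\eta(x))}\,d_xW(\eta^{x,j}).
\]
Since $E^xd_xW=0$, summation by parts gives
\begin{equation}\label{cov}
\mathrm{Cov}(W,W')=\sum_xE_\rho[\mathsf b_xW\,D_xW'].
\end{equation}
By \eqref{decay} and Young's convolution inequality in the variable $\eta(x)$, we have $\|\mathsf b_xW\|_q\le c\|d_xW\|_q\le c\|D_xW\|_{2q}$. Moreover $D_y\mathsf b_xW$ equals $\mathsf b_xD_yW$ if $y$ precedes $x$, and vanishes if $y$ follows $x$.

Let $\mathcal X$ be the class of extensive $W$ with $D_xW\prec\sigma$. By the last paragraph, if $W\in\mathcal X$, then $\mathsf b_xW$ is localized and $O_\prec(\sigma)$. For $m\ge1$, the functional
\[
\Theta_mW=\frac1{m!}\sum_x\mathsf b_xW\,(D_xV)^m
\]
is then extensive and $O_\prec(N^d\sigma^2)$. When $D_y$ is applied to a summand, at least one factor is not differentiated. So $D_y\Theta_mW\prec\sigma\sum_x\cT(x,y)\prec\sigma$, and $\Theta_mW\in\mathcal X$.

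Let $\Theta=\sum_{m\ge1}\theta^m\Theta_m$. As formal series in $\theta$, identity \eqref{cov} with $W'=e^{\theta V}$ reads
\[
E_\rho[We^{\theta V}]=E_\rho[W]\,E_\rho[e^{\theta V}]+E_\rho[(\Theta W)e^{\theta V}].
\]
Iterating from $W=V$ gives $\partial_\theta\log E_\rho e^{\theta V}=\sum_{j\ge0}E_\rho[\Theta^jV]$. The coefficient of each positive power of $\theta$ is a finite sum of terms that are $O_\prec(N^d\sigma^2)$. The last claim follows by taking $\sigma=1$ and polarizing.
\end{proof}

\begin{lem}\label{lem_interp}
Let $B_N$ be deterministic smooth functions on a fixed neighborhood of $0\in\R$, with $B_N^{(m)}\prec1$ there for every $m\ge1$. If $\delta>0$ and $B_N\prec\gamma_N$ on $[-N^{-\delta},N^{-\delta}]$, then $B_N^{(n)}(0)\prec N^{n\delta}\gamma_N$ for every $n$.
\end{lem}

\begin{proof}
Take $m\ge\max(n,2/\delta)$. The Taylor polynomial of degree $m$ differs from $B_N$ by $O_\prec(N^{-2})$ on the interval, so it is $O_\prec(\gamma_N)$ there. Rescale to $[-1,1]$ and use the equivalence of norms on polynomials of degree $m$.
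\end{proof}

\subsection{The conditional cumulants}\label{sec_cond}

Let $U^N_n(t,\rho)=N^{-d}E_\rho u_n(t)$.

\begin{thm}\label{thm_cond}
For every $n\ge1$, uniformly in $t\in[0,T]$ and in $\rho$ in any admissible family,
\begin{equation}\label{conv}
U^N_n(t,\rho)-U_n(t,\rho)\prec\gamma_N.
\end{equation}
Furthermore, under $\nu_\rho$,
\begin{equation}\label{conv2}
D_xu_n(t)-P_n(t,\rho)(x/N)\prec\gamma_N^{1/2},\qquad u_n(t)-E_\rho u_n(t)\prec N^{d/2}.
\end{equation}
\end{thm}

By \eqref{envelope} we have $n!\,U_n(0,\rho_0)=\Lambda_n^{\mathrm{dyn}}$, so this proves Theorem~\ref{main2}.

\begin{proof}
\textbf{Smoothness in space.} For $\zeta\in\TT^d$ let $u_n^\zeta$ be $u_n$ with the test functions $f_j(\cdot+\zeta)$. Define
\[
P^N_n(t,\rho)(\zeta)=E_{\rho(\cdot+\zeta)}\big[D_0u^\zeta_n(t)\big].
\]
By translation invariance, $P_n^N(t,\rho)(x/N)=E_\rho D_xu_n(t)$.

The functional $u_n$ is a homogeneous polynomial of degree $n$ in $(f_j)$. By polarization, each $\zeta$-derivative of $u_n^\zeta$ is a finite combination of functionals $u_n$ whose test functions lie in a bounded subset of $C^\infty$. It is therefore extensive by Proposition~\ref{prop_un}. The chain rule and Lemma~\ref{lem_prod}(iii) give
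\begin{equation}\label{smooth}
\|P_n^N(t,\rho)\|_{C^m(\TT^d)}\prec1\quad\text{for every }m.
\end{equation}
In particular, Riemann sums involving $P^N_n$ may be replaced by integrals with error $O_\prec(N^{-2})$.

\textbf{Concentration.} By Proposition~\ref{prop_un},
\[
\sum_y\|D_yD_xu_n\|_q^2\prec\gamma_N\sum_y\cT(x,y)\prec\gamma_N,\qquad\sum_y\|D_yv_{n,z,e}\|_q^2\prec N^{-2}\sum_y(1+|y|)^{2-2d}\prec\gamma_N.
\]
So Lemma~\ref{lem_prod}(i) gives, under $\nu_\rho$,
\begin{equation}\label{conc}
D_xu_n-E_\rho D_xu_n\prec\gamma_N^{1/2},\qquad v_{n,z,e}-E_\rho v_{n,z,e}\prec\gamma_N^{1/2}.
\end{equation}
It also gives the second claim in \eqref{conv2}.

\textbf{The approximate recursion.} Let $\rho_s$ be the hydrodynamic solution with $\rho_t=\rho$, and let $\phi(x)=\Phi(\rho_s(x/N))$. By \eqref{micro}, for $s\ne t_j$,
\[
N^d\frac{\mathrm d}{\mathrm ds}U_n^N(s,\rho_s)=\sum_x\big(\Delta\Phi(\rho_s)\big)(x/N)\,\partial_{\rho_x}E_{\rho_s}u_n-E_{\rho_s}[N^2\cL u_n]-E_{\rho_s}V_n.
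\]
Since $E_{\rho_s}[\sg_zW]=\phi(z)E_{\rho_s}W$, summation by parts gives
\[
E_{\rho_s}[N^2\cL u_n]=\sum_xN^2\dl\phi(x)\,E_{\rho_s}D_xu_n.
\]
By Lemma~\ref{lem_prod}(ii) and \eqref{reg2},
\begin{equation}\label{deriv}
\partial_{\rho_x}E_{\rho_s}u_n=E_{\rho_s}D_xu_n+O_\prec(\gamma_N).
\end{equation}
Also $N^2\dl\phi(x)=(\Delta\Phi(\rho_s))(x/N)+O(N^{-2})$. So the first two terms cancel up to $O_\prec(N^d\gamma_N)$.

In $E_{\rho_s}V_n$, write each $v_{n_i,z,e}$ as its mean plus a fluctuation. Terms with exactly one fluctuation have mean zero. So by \eqref{conc}, each product may be replaced by the product of the means, with error $O_\prec(\gamma_N)$. By \eqref{smooth},
\[
E_{\rho_s}v_{i,z,e}=\Big(e\cdot\nabla P_i^N+\frac1{2N}(e\cdot\nabla)^2P_i^N\Big)(z/N)+O_\prec(N^{-2}).
\]
The resulting terms of order $N^{-1}$ come from $m=2$ and $m=3$ in \eqref{micro}. They are odd in $e$, so they cancel. Integrating in $s$ and adding the jumps at the times $t_j$, we obtain
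\begin{equation}\label{recN}
\begin{aligned}
U^N_n(t,\rho)={}&\mathbf 1_{\{n=1\}}\sum_{t_j\ge t}\int_{\TT^d}f_j\,\rho_{t_j}\\
&+\sum_{i=1}^{n-1}\int_t^T\!\!\int_{\TT^d}\Phi(\rho_s)\,\nabla P^N_i(s,\rho_s)\cdot\nabla P^N_{n-i}(s,\rho_s)\dd s+O_\prec(\gamma_N).
\end{aligned}
\end{equation}

\textbf{Differentiating the error.} Suppose that \eqref{conv} holds for an index $i$ and every admissible family. Let $\psi$ lie in a bounded subset of $C^\infty$. For $\theta$ in a fixed neighborhood of zero, the profiles $\rho+\theta\psi$ form an admissible family. The function $\theta\mapsto(U_i^N-U_i)(t,\rho+\theta\psi)$ is then $O_\prec(\gamma_N)$, and its derivatives are $O_\prec(1)$ by Lemma~\ref{lem_prod}(iii).

Lemma~\ref{lem_interp}, with $\delta$ arbitrarily small, shows that its first derivative at zero is $O_\prec(\gamma_N)$. By \eqref{envelope} and \eqref{deriv}, this means
\begin{equation}\label{weak}
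\int_{\TT^d}\psi\,\big(P_i^N-P_i\big)(t,\rho)\prec\gamma_N.
\end{equation}
The same bound holds if $\psi$ depends on $N$ and only satisfies $\|\psi\|_{C^m}\prec1$ for every $m$. Indeed, for every $\delta>0$ the functions $N^{-\delta}\psi$ then form a bounded subset of $C^\infty$.

\textbf{Conclusion.} For $n=1$, estimate \eqref{conv} follows from \eqref{recN} and \eqref{rec}. Suppose that it holds for all indices less than $n$. The difference of the space integrals in \eqref{recN} and \eqref{rec} is
\[
-\int_{\TT^d}(P_i^N-P_i)\,\nabla\cdot\big(\Phi(\rho_s)\nabla P^N_{n-i}\big)-\int_{\TT^d}(P_{n-i}^N-P_{n-i})\,\nabla\cdot\big(\Phi(\rho_s)\nabla P_i\big).
\]
This is $O_\prec(\gamma_N)$ by \eqref{smooth} and \eqref{weak}. Thus \eqref{conv} holds for all $n$.

Finally, take $\psi=P_n^N-P_n$ in \eqref{weak}. This gives $\|P_n^N-P_n\|_{L^2}\prec\gamma_N^{1/2}$. Interpolating with \eqref{smooth} for arbitrarily large $m$ gives the same bound in $L^\infty$. With \eqref{conc}, this proves the first claim in \eqref{conv2}.
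\end{proof}

\subsection{The full cumulants}\label{sec_full}

It remains to expand $\log\E e^{\lambda F_N}=\log E_{\rho_0}e^{\Psi(0)}$. We change the initial profile to the one selected by \eqref{bc}. After this change, what is left of $\Psi(0)$ has small first differences.

\begin{thm}\label{thm_full}
For every $n\ge1$ we have $N^{-d}\kappa_n(F_N)-\Lambda_n\prec\gamma_N$.
\end{thm}

\begin{proof}
Fix $M>n$. Let $(\rho^\lambda,p^\lambda)$ be the formal solution of \eqref{Ham} and \eqref{bc}. For real $|\lambda|\le1$ define
\[
p_\lambda=\sum_{i=1}^M\lambda^ip^{(i)}(0),\qquad\varrho_\lambda=\Phi^{-1}\big(\Phi(\rho_0)e^{p_\lambda}\big),\qquad z_\lambda=\log\frac{Z(\Phi(\varrho_\lambda))}{Z(\Phi(\rho_0))}.
\]
The profiles $\varrho_\lambda$ form an admissible family, and they agree with $\rho^\lambda(0)$ up to order $M$. By uniqueness of formal solutions, $p^\lambda(0)=P(0,\rho^\lambda(0))$. Hence, uniformly on $\TT^d$,
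\begin{equation}\label{fixed}
\sum_{i=1}^M\lambda^iP_i(0,\varrho_\lambda)=p_\lambda+O(|\lambda|^{M+1}).
\end{equation}
Let
\[
V_\lambda=\sum_{i=1}^M\lambda^iu_i(0)-\sum_xp_\lambda(x/N)\eta(x),
\]
and let $\kappa^\lambda_m$ denote cumulants under $\nu_{\varrho_\lambda}$. We compare the two functions
\begin{align*}
\mathcal A_N(\lambda)&=N^{-d}\sum_xz_\lambda(x/N)+N^{-d}\sum_{m=1}^M\frac{\kappa^\lambda_m(V_\lambda)}{m!},\\
\mathcal A(\lambda)&=\int_{\TT^d}(z_\lambda-p_\lambda\varrho_\lambda)+\sum_{i=1}^M\lambda^iU_i(0,\varrho_\lambda).
\end{align*}

\textbf{The Taylor coefficients.} Changing the measure from $\nu_{\rho_0}$ to $\nu_{\varrho_\lambda}$ gives the identity
\[
\log\E e^{\lambda F_N}=\sum_xz_\lambda(x/N)+\log E_{\varrho_\lambda}\exp\Big(\Psi(0)-\sum_xp_\lambda(x/N)\eta(x)\Big).
\]
By \eqref{growth}, the exponent is $O(|\lambda||\eta|)$ and differs from $V_\lambda$ by $O(|\lambda|^{M+1}|\eta|^{M+1})$. So for fixed $N$ and $\lambda\to0$, the right-hand side is $N^d\mathcal A_N(\lambda)+O(|\lambda|^{M+1})$. Thus
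\[
\mathcal A_N^{(n)}(0)=N^{-d}\kappa_n(F_N).
\]
On the other hand $\partial_\lambda z_\lambda=\varrho_\lambda\partial_\lambda p_\lambda$. So \eqref{envelope} and \eqref{fixed} show that $\mathcal A'(\lambda)$ agrees with $\sum_j\int f_j\rho^\lambda(t_j)$ up to order $M-1$. Thus $\mathcal A^{(n)}(0)=\Lambda_n$.

\textbf{Bounds on the derivatives.} Differentiating a joint cumulant under $\nu_{\varrho_\lambda}$ either differentiates one of its arguments or adds the argument $\sum_x\partial_\lambda p_\lambda(x/N)\eta(x)$. So every derivative of $\kappa_m^\lambda(V_\lambda)$ is a finite sum of joint cumulants of extensive functionals. Those with at least two arguments are $O_\prec(N^d)$ by Lemma~\ref{lem_prod}(iv). Those with one argument are $O_\prec(N^d)$ by \eqref{conv}. Hence all derivatives of $\mathcal A_N-\mathcal A$ are $O_\prec(1)$ on $[-1,1]$.

\textbf{The comparison.} Let $|\lambda|\le N^{-1/M}$, so that $|\lambda|^{M+1}\le N^{-1}\le\gamma_N^{1/2}$. By \eqref{conv2} and \eqref{fixed}, we have $D_xV_\lambda\prec\gamma_N^{1/2}$ under $\nu_{\varrho_\lambda}$. By Lemma~\ref{lem_prod}(iv), the terms of $\mathcal A_N$ with $m\ge2$ are $O_\prec(\gamma_N)$. By \eqref{conv}, the remaining terms equal $\mathcal A(\lambda)+O_\prec(\gamma_N)$. Lemma~\ref{lem_interp} now gives
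\[
N^{-d}\kappa_n(F_N)-\Lambda_n\prec N^{n/M}\gamma_N.
\]
Since $M$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_edge}]
Let $\mathcal Z_N$ be a centered Gaussian variable with the variance of $Y_N$. For a polynomial $\varphi$, the formula for moments in terms of cumulants is the finite identity
\[
\E\varphi(Y_N)=\E\Big[\Big(\exp\Big(\sum_{n\ge3}\frac{\kappa_n(Y_N)}{n!}\frac{\mathrm d^n}{\mathrm dy^n}\Big)\varphi\Big)(\mathcal Z_N)\Big].
\]
By Theorem~\ref{thm_full}, $\kappa_n(Y_N)=N^{-d(n-2)/2}(\Lambda_n+O_\prec(\gamma_N))$ for $n\ge2$. The term linear in $\kappa_3$ gives the stated correction, and all later terms are $O(N^{-d})$. This proves the second statement. Replacing the variance by $\Lambda_2$ costs $O_\prec(\gamma_N)$, which proves the first.
\end{proof}

\end{document}
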